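# Bounded t-structures on Kleinian singularities and threefold flops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the bounded t-structures on the derived category of sheaves supported on the exceptional fibre of a Kleinian singularity or of a threefold flopping contraction. Up to mutation, each is a perverse coherent t-structure on a partial contraction. As applications we classify the spherical objects, prove that the whole space of stability conditions is connected, and find generators for the autoequivalence group of every minimal surface of general type.

## 1. Introduction

### 1.1. Background and aim

Sun [Su] described the bounded t-structures on a weighted projective line of domestic or tubular type, extending the case of $\mathbb P^1$ [GKR]. In the domestic case a heart either has finite length, or is glued from representation-finite pieces and a tilt determined by a subset $P\subset\mathbb P^1$. His method rests on heredity and on Ext-projective objects.

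We treat the same problem for Calabi–Yau categories of dimensions two and three, where neither tool is available. In dimension two we consider Kleinian singularities, whose categories are the Calabi–Yau completions of those of domestic weighted projective lines. In dimension three we consider flops.

The closest earlier results are the following.

- Hara and Wemyss [HaW] classified the bounded t-structures and spherical objects of the null subcategory $\ker\mathbf Rf_*$, in which every heart has finite length. See also [BDL].
- Shimpi [Sh] classified the hearts of the whole category that are a single tilt away from perverse coherent sheaves, as a first step towards describing all t-structures and spherical objects. We understand that he has also treated neighbourhoods of a single rational curve.
- For surfaces of type $A$, spherical objects, autoequivalences and stability conditions were determined in [IU, IUU]. Spherical objects for the Atiyah flop were determined in [KS].
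- One component of the space of stability conditions was described in [Br, To1, HiW].

To our knowledge the general classification was open.

### 1.2. Main results

Let $R$ be a complete local $\mathbb C$-algebra and let $f:X\to\operatorname{Spec}R$ be either

- **(S)** the minimal resolution of a Kleinian singularity, or
- **(F)** a flopping contraction of a threefold with at worst Gorenstein terminal singularities.

The reduced closed fibre $C$ is a connected union of smooth rational curves $C_i$, $i\in I$. Let $\mathcal D=\mathcal D(X)\subset D^b(\operatorname{coh}X)$ consist of the complexes supported on $C$, and let $\delta$ be the class of a skyscraper sheaf.

A *model* $X'$ is $X$ in case (S), and an iterated flop of $X$ in case (F). The *mutation equivalences* $\Phi:\mathcal D(X')\to\mathcal D$ are composed of spherical twists in case (S) and of mutation functors in case (F); see §2.2.

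On a model, choose $T\subset I$ and a generic $\theta:K_0\to\mathbb R$ with $\theta(\delta)=1$. Let $\mathcal F$ consist of the sheaves supported on $C_T=\bigcup_{i\in T}C_i$ all of whose nonzero subsheaves have $\theta<0$. Put
$$\mathcal P(T,\theta)=\mathcal F[1]*{}^{\perp}\mathcal F .$$
We call the hearts $\mathcal A=\Phi\mathcal P(T,\theta)$ *standard*.

Let $\operatorname{Sp}\mathcal A$ be the space obtained from $C$ by collapsing each connected component of $C_T$ to a point. It consists of closed points $y$ and generic points $\eta_j$, $j\notin T$. Objects of $\mathcal D$ have supports in it, and we will see that these depend only on $\mathcal A$.

A function $p:\operatorname{Sp}\mathcal A\to\mathbb Z$ is *monotone* if $p(\eta_j)\le p(y)$ whenever $y\in\overline{\{\eta_j\}}$. It is a *perversity* if moreover $p(y)\le p(\eta_j)+1$ for all such pairs. For monotone $p$ put
$$\mathcal U(\mathcal A,p)=\{M\in\mathcal D\mid \operatorname{supp}H^k_{\mathcal A}(M)\subset\{p\ge k\}\text{ for all }k\}.$$

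**Theorem 1.1.** *The map $(\mathcal A,p)\mapsto\mathcal U(\mathcal A,p)$ is a bijection from pairs of a standard heart and a perversity to aisles of bounded t-structures on $\mathcal D$. For the heart $\mathcal H$ of such a t-structure, exactly one of the following holds:*

1. *$T=I$, and $\mathcal H$ is a length category obtained from perverse coherent sheaves by simple tilts and a shift;*
2. *$T\ne I$, and $\mathcal H$ has infinitely many simple objects and is not of finite length. It is noetherian iff $p$ is constant.*

On each uncontracted curve, a perversity selects the subset $P$ of closed points at which $p$ jumps. This is the counterpart of Sun's subset $P$.

Theorem 1.1 comes from a stronger statement. A *pre-aisle* is a subcategory closed under extensions and $[1]$. It is *bounded* if it lies between $\mathcal D^{\le -N}$ and $\mathcal D^{\le N}$ for some $N$.

**Theorem 1.2.** *Every bounded pre-aisle of $\mathcal D$ equals $\mathcal U(\mathcal A,p)$ for a standard heart $\mathcal A$ and a bounded monotone function $p$.*

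**Corollary 1.3.** *Let $G\in\mathcal D$ satisfy $\operatorname{End}G=\mathbb C$ and $\operatorname{Hom}(G,G[k])=0$ for $k<0$; for instance, let $G$ be spherical. Then $G$ is a shift of $\Phi(\mathcal O_x)$ for a mutation equivalence $\Phi$, or a simple object of a heart as in Theorem 1.1(1).*

**Corollary 1.4.** *The space $\operatorname{Stab}\mathcal D$ is connected.*

**Corollary 1.5.** *Let $Y$ be a smooth projective minimal surface of general type. Then $\operatorname{Aut}D^b(Y)$ is generated by $[1]$, $\operatorname{Pic}Y$, $\operatorname{Aut}Y$ and the twists in spherical objects supported on $(-2)$-curves.*

Corollary 1.5 was proved in [IU] when the canonical model has only singularities of type $A$. We do not treat the Calabi–Yau analogues of the tubular and wild types, nor the conjectures in [Su, §5].

### 1.3. Sketch of this article

§2 collects preliminaries. §3 studies standard hearts; its description of their tilts is close to [Sh], and we prove the form we need. §4 proves the two theorems, and §5 the corollaries.

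Repeatedly tilting a heart towards a given t-structure leads out of the class of standard hearts. We therefore approximate a pre-aisle from inside by the larger class of pre-aisles $\mathcal U(\mathcal A,p)$, and show that an approximation which is not exact can be improved.

The definition of $\mathcal U(\mathcal A,p)$ and the perversity condition follow the theory of perverse coherent sheaves [AB] and the classification of aisles over commutative rings [St, AJS].

### 1.4. Notation and conventions

Subcategories are strictly full and contain $0$. We write $\mathcal X*\mathcal Y$ for the objects $M$ admitting a triangle $A\to M\to B$ with $A\in\mathcal X$ and $B\in\mathcal Y$. Perpendicular categories are taken with respect to $\operatorname{Hom}$ in degree zero.

We write $\operatorname{coh}$ for the sheaves supported on the closed fibre of the model under consideration. The fibre of a morphism is its cone shifted by $[-1]$. Once $\Phi$ is fixed, we use it to identify $\mathcal D(X')$ with $\mathcal D$.

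## 2. Preliminaries

### 2.1. Tilts and numerical torsion pairs

A torsion pair $(\mathcal T,\mathcal F)$ in a heart has an *upper tilt* $\mathcal F*\mathcal T[-1]$ and a *lower tilt* $\mathcal F[1]*\mathcal T$ [HRS]. The upper tilts are exactly the hearts whose aisles lie between $\mathcal D^{\le0}$ and $\mathcal D^{\le1}$, and dually for lower tilts. A *simple tilt* is the upper tilt at the torsion class, or the lower tilt at the torsion-free class, of objects filtered by one simple object.

Let $\zeta=(\zeta_1,\dots,\zeta_r)$ be real functionals on $K=K_0(\mathcal D)$, with values ordered lexicographically. A heart is *$\zeta$-positive* if $\zeta>0$ on its nonzero objects.

A heart has at most one $\zeta$-positive upper tilt. Indeed, given two, a nonzero morphism from the torsion class of one to the torsion-free class of the other would have an image with both $\zeta<0$ and $\zeta>0$. The same holds for lower tilts.

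In a length heart $\mathsf L$, the class
$$\mathcal T_\zeta=\{E\mid\zeta(Q)<0\text{ for all nonzero quotients }Q\text{ of }E\}$$
is a torsion class. Its torsion-free class consists of the objects all of whose subobjects have $\zeta\ge0$ (cf. [BKT]). Denote the upper tilt by $\mathsf L_\zeta$. An object has only finitely many classes of quotients, so
$$E\in\mathcal T_{(\zeta_1,\zeta_2)}\iff E\in\mathcal T_{\zeta_1+\varepsilon\zeta_2}\text{ for all small }\varepsilon>0. \tag{2.1}$$

### 2.2. Length hearts and mutation

On each model, let $\operatorname{Per}$ be the heart of perverse coherent sheaves supported on the closed fibre [VdB]. It is a lower tilt of $\operatorname{coh}$ and has finite length, with $|I|+1$ simple objects. The group $K$ is free on $\delta$ and the classes $[\mathcal O_{C_i}]$. Line bundles exist with arbitrary prescribed degrees on the $C_i$.

Since $\operatorname{Per}$ has finitely many simple objects, the aisle of any bounded t-structure is a bounded pre-aisle [Su, Example 2.2].

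Let $\mathbb L$ be the set of hearts obtained from $\operatorname{Per}(X)$ by iterated simple tilts. Put
$$\mathbb E=\{\theta\in\operatorname{Hom}(K,\mathbb R)\mid\theta(\delta)=1\},\qquad V=\{\xi\in\operatorname{Hom}(K,\mathbb R)\mid\xi(\delta)=0\}.$$

In case (S), the mutation equivalences form the group generated by the twists in the simple objects of $\operatorname{Per}$. In case (F), they are the composites $\mathcal D(X')\to\mathcal D$ of Van den Bergh's equivalences, mutation functors between modification algebras, their inverses, and the isomorphisms of these algebras given by $\operatorname{Pic}X$.

We use the following known facts. They are due to Bridgeland [Br] in case (S), and to Wemyss, Iyama–Wemyss and Hirano–Wemyss [We, IW, HiW] in case (F).

**Theorem 2.1.** *There is a locally finite arrangement of hyperplanes in $\mathbb E$, called walls, with finitely many directions. These directions cut $V$ into chambers and faces. The following hold.*

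1. *Each $\mathsf L\in\mathbb L$ has finite length, and $A(\mathsf L)=\{\theta\in\mathbb E\mid\theta>0\text{ on }\mathsf L\setminus0\}$ is an alcove. It is a simplex with facets $\theta(S)=0$, for $S$ simple. Either simple tilt at $S$ replaces it by the alcove across that facet.*
2. *For a mutation equivalence $\Phi$ we have $\Phi(\operatorname{Per})\in\mathbb L$ and $[\Phi\mathcal O_x]=\delta$. The cone $\mathfrak c(\Phi)=\{\xi\in V\mid\xi(\Phi\mathcal O_{C_i})>0\ \forall i\}$ is a chamber.*
3. *For each chamber $\mathfrak c$ there are an alcove and a full lattice of translations of the arrangement such that every $\mathsf L\in\mathbb L$ whose alcove is one of the resulting translates equals $\Phi(\operatorname{Per})$ for some $\Phi$ with $\mathfrak c(\Phi)=\mathfrak c$.*
4. *Mutation equivalences are restrictions of $R$-linear equivalences $D^b(\operatorname{coh}X')\to D^b(\operatorname{coh}X)$ that are t-exact over the punctured spectrum of $R$.*

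We call $\theta\in\mathbb E$ *generic* if it lies on no wall.

### 2.3. Two lemmas on sheaves

**Lemma 2.2.** *Let $\Phi$ be a composite of mutation equivalences and their inverses. Then the cohomology sheaf $H^0(\Phi\mathcal O_x)$ is nonzero for every closed point $x$.*

*Proof.* Choose an integral one-dimensional closed subscheme $\Delta$ through $x$ that is not contained in the closed fibre. It is finite over $R$, hence local. Choose $g$ in the maximal ideal of $R$ and nonzero on $\Delta$.

By Theorem 2.1(4), $H=H^0(\Phi\mathcal O_\Delta)$ is nonzero. By Nakayama's lemma $H/gH\ne0$, and this sheaf embeds in $H^0(\Phi(\mathcal O_\Delta/g))$. Since $\mathcal O_\Delta/g$ is filtered by copies of $\mathcal O_x$, the claim follows. ∎

**Lemma 2.3.** *Let $B\in\mathcal D$ have support not containing $C_j$. A morphism $B\to\mathcal O_{C_j}(a)$ vanishes after composition with a suitable inclusion $\mathcal O_{C_j}(a)\to\mathcal O_{C_j}(a')$. A morphism $\mathcal O_{C_j}(a)\to B$ vanishes on a suitable subsheaf $\mathcal O_{C_j}(a')$.*

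*Proof.* The local Ext sheaves are supported on the finite set $C_j\cap\operatorname{Supp}B$. So the morphism spaces are sums of finite length modules over the local rings at these points. Twist by a large multiple of this finite set. Locally the inclusion is then multiplication by a high power of a parameter of $C_j$. ∎

## 3. Standard hearts

### 3.1. Tilting along a ray

Fix $\mathsf L\in\mathbb L$ and $\theta_0\in A(\mathsf L)$. For $\xi\in V$, the heart $\mathsf L_\xi=\mathsf L_{(\xi,\theta_0)}$ is $(\xi,\theta_0)$-positive. For generic $\theta$, let $\operatorname{Inv}(\xi,\theta)$ be the set of walls that separate $\theta_0$ from $\theta+k\xi$ for all large $k$.

**Lemma 3.1.** *Let $\theta,\theta'$ be generic.*

1. *$\mathsf L_\theta\in\mathbb L$ and $\theta\in A(\mathsf L_\theta)$.*
2. *If $\operatorname{Inv}(\xi,\theta)\subset\operatorname{Inv}(\xi',\theta')$, then $\mathcal T_{(\xi,\theta)}\subset\mathcal T_{(\xi',\theta')}$. In particular $\mathcal T_{(\xi,\theta)}$ depends only on the face of $\xi$ and the alcove of $\theta$.*
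3. *$\mathsf L_{(\xi,\theta)}=\mathsf L'_\xi$, where $\mathsf L'=\mathsf L_{\theta+k\xi}$ for large $k$ with $\theta+k\xi$ generic. This heart is $(\xi,\theta)$-positive.*

*Proof.* Follow a minimal gallery from $\theta_0$ to $\theta$, taking the upper simple tilt at each step. Suppose that the current heart is an upper tilt of $\mathsf L$, and let $S$ be its simple object defining the next wall. This wall has not yet been crossed, so $\theta_0(S)>0$. Hence $S$ lies in $\mathsf L$ rather than $\mathsf L[-1]$.

The next heart is therefore again an upper tilt of $\mathsf L$, at a larger torsion class. The last heart is $\theta$-positive, so it is $\mathsf L_\theta$. This proves (1). It also proves (2) for $\xi=\xi'=0$, because some minimal gallery to $\theta'$ then passes through the alcove of $\theta$.

Only finitely many walls separate $\theta_0$ from $\theta$. So the finite sets $\operatorname{Inv}(0,\theta+k\xi)$ increase for large $k$, with union $\operatorname{Inv}(\xi,\theta)$. By (2.1), $\mathcal T_{(\xi,\theta)}$ is the increasing union of the corresponding classes $\mathcal T_{\theta+k\xi}$. This gives (2).

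In particular $\mathsf L_{(\xi,\theta)}$ is an upper tilt of $\mathsf L'$. On the nonzero objects of its torsion class in $\mathsf L'$ we have $(\xi,\theta)<0$ and $\theta+k\xi>0$, hence $\xi<0$. On its torsion-free class we have $\xi\ge0$. So it is $\mathsf L'_\xi$, which is $(\xi,\theta+k\xi)$-positive, or equivalently $(\xi,\theta)$-positive. ∎

**Proposition 3.2.**

1. *If $\xi$ lies in a chamber $\mathfrak c$, then $\mathsf L_\xi=\Phi(\operatorname{coh})$ for a mutation equivalence with $\mathfrak c(\Phi)=\mathfrak c$.*
2. *Let $\Phi$ be a mutation equivalence, let $\xi\in\overline{\mathfrak c(\Phi)}$, and put $T=\{i\mid\xi(\Phi\mathcal O_{C_i})=0\}$. For generic $\theta$, the heart $\Phi\mathcal P(T,\theta)$ is the unique $(\xi,\theta)$-positive lower tilt of $\Phi(\operatorname{coh})$. It equals $\mathsf L'_\xi$ for some $\mathsf L'\in\mathbb L$ with $\theta\in A(\mathsf L')$.*

*Consequently the standard hearts are exactly the hearts $\mathsf L_\xi$, with $\mathsf L\in\mathbb L$ and $\xi\in V$.*

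*Proof.* For $\xi'\in\mathfrak c(\Phi)$, the heart $\Phi(\operatorname{coh})$ is $(\xi',\theta)$-positive for every $\theta\in\mathbb E$. So whenever it is an upper tilt of some $\mathsf L'\in\mathbb L$, it equals $\mathsf L'_{\xi'}$.

(1) Choose $\theta\in\theta_0+\mathfrak c$ in one of the alcoves of Theorem 2.1(3), so that $\mathsf L_\theta=\Phi(\operatorname{Per})$. By Lemma 3.1(2) we may take $\xi=\theta-\theta_0$. Then $\mathcal T_\theta\subset\mathcal T_\xi$, so $\mathsf L_\xi$ is a $(\xi,\theta)$-positive upper tilt of $\Phi(\operatorname{Per})$. Hence it is $\Phi(\operatorname{coh})$.

(2) Suppose that $\mathsf L'\in\mathbb L$ is a lower tilt of $\operatorname{coh}$. A simple object $S$ of $\mathsf L'$ is a sheaf or a shifted sheaf. Take the lower simple tilt at $S$ in the first case and the upper one in the second. The result is again a lower tilt of $\operatorname{coh}$.

Starting from $\operatorname{Per}$, we thus reach a lower tilt $\mathsf L'\in\mathbb L$ of $\operatorname{coh}$ with $\theta\in A(\mathsf L')$. By Lemma 3.1(2), the aisle of $\mathsf L'_\xi$ lies between those of $\mathsf L'$ and $\mathsf L'_{\xi'}=\operatorname{coh}$. So $\mathsf L'_\xi$ is a $(\xi,\theta)$-positive lower tilt of $\operatorname{coh}$.

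Since $\xi\ge0$ on sheaves, its torsion-free class consists of the sheaves with $\xi=0$ all of whose nonzero subsheaves have $\theta<0$. This is the class defining $\mathcal P(T,\theta)$.

For the last assertion, choose a chamber $\mathfrak c$ with $\xi\in\overline{\mathfrak c}$ and apply (1) and (2). ∎

### 3.2. Supports

Let $\mathcal A=\mathcal P(T,\theta)=\mathsf L_\xi$. For $M\in\mathcal D$, let $\operatorname{supp}M$ be the image of its support in $\operatorname{Sp}\mathcal A$. For a closed point $y$, let $\mathcal D_y$ consist of the objects supported over $y$. Put $\mathcal A_y=\mathcal A\cap\mathcal D_y$, and let $n_y$ be the number of curves over $y$.

Skyscraper sheaves lie in $\mathcal A$, and so do all $\mathcal O_{C_j}(a)$ with $j\notin T$.

**Lemma 3.3.**

1. *$\operatorname{supp}M=\bigcup_k\operatorname{supp}H^k_{\mathcal A}(M)$. The objects of $\mathcal A$ supported in a given specialization-closed subset form a Serre subcategory.*
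2. *For $E\in\mathcal A$, a closed point $y$ lies in $\operatorname{supp}E$ iff $E$ has a nonzero quotient in $\mathcal A_y$.*
3. *The finite length objects of $\mathcal A$ are those with $\xi=0$. They form $\bigoplus_y\mathcal A_y$, and the $\mathcal A_y$ are its blocks. The classes of the $n_y+1$ simple objects of $\mathcal A_y$ form a basis of the subgroup $K_y\subset K$ spanned by $\delta$ and the curves over $y$.*
4. *If $\eta_j\in\operatorname{supp}E$, then $E$ has a subobject $\mathcal O_{C_j}(a)$ and a nonzero morphism to some $\mathcal O_{C_j}(a')$. Hence every $E$ has a finite filtration whose factors have finite length or are of the form $\mathcal O_{C_j}(a)$ with $\eta_j\in\operatorname{supp}E$.*
5. *$\mathcal A$ is noetherian.*

*Proof.* (1) At $\eta_j$, cohomology with respect to $\mathcal A$ agrees with ordinary cohomology. Suppose that $y$ is not a specialization of any generic point in the support of an object. Then the object is the sum of an object of $\mathcal D_y$ and one supported away from $y$, and these two subcategories are completely orthogonal. Applying this to cohomology objects, subobjects and quotients gives (1).

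(2) If the sheaf $H^0(E)$ is nonzero over $y$, then $E$ maps nontrivially to a skyscraper sheaf over $y$. Otherwise the part of $E$ over $y$ is a direct summand.

(3) The objects with $\xi=0$ are those supported on closed points. They form an exact abelian subcategory of $\mathsf L$, so they have finite length. By (2), any other object has infinitely many simple quotients.

The category $\mathcal D_y$ is generated by skyscrapers and line bundles on the curves over $y$, and these are linked by nonzero morphisms. So $\mathcal D_y$ is indecomposable, and $K_0(\mathcal D_y)=K_y$.

(4) The sheaf $H^0(E)$ has a subsheaf and a quotient that are line bundles on $C_j$. By Lemma 2.3, the inclusion lifts to $E$ after passing to a smaller line bundle. The kernel of the lift has finite length. It vanishes because $\mathcal O_{C_j}(a)$ receives no nonzero morphism from such an object. The filtration is obtained by induction on the multiplicities at the generic points.

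(5) Multiplicities stabilize along an ascending chain, so it suffices to bound the finite length subobjects of an object $E$. Let $E'$ be the quotient of $H^0(E)$ by its largest subsheaf with finite support in $\operatorname{Sp}\mathcal A$. Then $E'\in\mathcal A$ has no nonzero subobject of finite length, and the kernel of $E\to E'$ has finite length. ∎

Thus the closed points of $\operatorname{Sp}\mathcal A$ are the blocks of finite length objects. Its generic points are the simple objects of the quotient of $\mathcal A$ by the finite length objects. Supports, specializations and the numbers $n_y$ depend only on $\mathcal A$, so we may change the model freely.

If $n_y>0$ and $S\in\mathcal A_y$ is simple, then
$$[S]\notin\mathbb R\delta. \tag{3.1}$$
Otherwise all skyscrapers over $y$ would be filtered by $S$ alone, and there would be nonzero morphisms between distinct ones.

### 3.3. Tilting inside a block

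**Proposition 3.4.** *Let $\mathcal A$ be standard, let $n_y>0$, and let $\mathcal T\subset\mathcal A_y$ be a torsion class. There is a torsion class $\mathcal T'\subset\mathcal T$ with the following properties.*

- *On a common model, $\mathcal A=\mathcal P(T,\theta_0)$ and its upper tilt at $\mathcal T'$ is $\mathcal A'=\mathcal P(T',\theta')$. Here $T'\subset T$, and $T\setminus T'$ consists of curves over $y$.*
- *Either $T'\neq T$, or $\mathcal T'=\mathcal T$.*

*Proof.* Write $\mathcal A=\mathsf L_\xi$ and choose $\theta_0\in A(\mathsf L)$. Choose an affine subspace $\mathbb E_y\subset\mathbb E$ through $\theta_0$ whose points agree with $\theta_0$ on $K_z$ for all $z\ne y$, and which restricts bijectively to the functionals on $K_y$ with $\theta(\delta)=1$.

For generic $\theta\in\mathbb E_y$, let $\mathcal T(\theta)$ be the torsion class $\mathcal T_\theta$ formed in the length category $\mathcal A_y$. The finite length objects of $\mathcal A$ are the objects of $\mathsf L$ with $\xi=0$ all of whose subobjects have $\xi\ge0$. Hence $\mathcal T_{(\xi,\theta)}=\mathcal T_\xi*\mathcal T(\theta)$.

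So the upper tilt of $\mathcal A$ at $\mathcal T(\theta)$ is $\mathsf L_{(\xi,\theta)}$. By Lemma 3.1 it is standard and depends only on the alcove of $\theta$. Its block $\mathcal B$ at $y$ is the upper tilt of $\mathcal A_y$ at $\mathcal T(\theta)$.

*Claim: if $\mathcal T(\theta)\subsetneq\mathcal T$, then $\mathcal T(\theta)\subsetneq\mathcal T(\theta')\subset\mathcal T$ for some generic $\theta'\in\mathbb E_y$.*

Take a nonzero $E\in\mathcal T\cap\mathcal T(\theta)^\perp$ and a simple quotient $S$ of $E$ in $\mathcal B$. Then $S\in\mathcal A_y$, and the cokernel of $E\to S$ in $\mathcal A_y$ lies in $\mathcal T(\theta)$. Thus $S\in\mathcal T$.

The upper simple tilt $\mathcal B'$ of $\mathcal B$ at $S$ is therefore the upper tilt of $\mathcal A_y$ at a torsion class $\mathcal T''$ with $\mathcal T(\theta)\subsetneq\mathcal T''\subset\mathcal T$.

By Lemma 3.3(3) and (3.1), some $\theta_1\in\mathbb E_y$ vanishes on $S$ and is positive on the other simple objects of $\mathcal B$. Then $\mathcal B'$ is $(\theta_1,-\theta)$-positive, so $\mathcal T''=\mathcal T_{(\theta_1,-\theta)}$ in $\mathcal A_y$.

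For small $\varepsilon>0$, the points $\theta'=(\theta_1-\varepsilon\theta)/(1-\varepsilon)$ lie in one alcove, so $\mathcal T(\theta')$ is independent of $\varepsilon$. By (2.1) it equals $\mathcal T''$. This proves the claim.

Start from $\mathcal T(\theta_0)=0$ and apply the claim repeatedly. There are two cases.

*The process stops at $\mathcal T(\theta')=\mathcal T$.* Put $\mathcal T'=\mathcal T$ and $\eta=\theta'-\theta_0$. Then $\mathcal T_{(\xi,\theta')}\subset\mathcal T_{(\xi,\eta)}$.

*The process produces an infinite sequence $\theta_k$.* These points lie in distinct alcoves, so the sequence is unbounded. Let $\eta$ be a limit direction of a subsequence tending to infinity, and let $\mathcal T'$ be the class $\mathcal T_\eta$ formed in $\mathcal A_y$. Each object of $\mathcal T'$ lies in some $\mathcal T(\theta_k)$, so $\mathcal T'\subset\mathcal T$. The upper tilt of $\mathcal A$ at $\mathcal T'$ is $\mathsf L_{(\xi,\eta)}$.

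In both cases $\xi+\varepsilon\eta$ stays in one face for small $\varepsilon>0$. So $\mathcal T_{(\xi,\eta)}=\mathcal T_{\xi+\varepsilon\eta}$ by Lemma 3.1(2) and (2.1). Choose a chamber whose closure contains that face, and the corresponding model from Proposition 3.2(1).

Both $\mathcal A$ and $\mathcal A'$ are lower tilts of $\operatorname{coh}$ on this model, and Proposition 3.2(2) identifies them. In the first case $T'=T$. In the second, $T'=\{i\in T\mid\eta(\mathcal O_{C_i})=0\}$, and $\eta$ is nonzero on $K_y$ but zero on $K_z$ for $z\neq y$. ∎

## 4. Bounded t-structures on $\mathcal D$

### 4.1. The pre-aisles $\mathcal U(\mathcal A,p)$

Let $p$ be monotone and bounded. By Lemma 3.3(1), $\mathcal U(\mathcal A,p)$ is a bounded pre-aisle. By Lemma 3.3(4), it is the smallest pre-aisle containing
$$\mathcal A_y[-p(y)]\quad(y\text{ closed}),\qquad\mathcal O_{C_j}(a)[-p(\eta_j)]\quad(j\notin T,\ a\in\mathbb Z). \tag{4.1}$$

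**Proposition 4.1.** *$\mathcal U=\mathcal U(\mathcal A,p)$ is an aisle iff $p$ is a perversity. In that case, $B\in\mathcal U^\perp$ whenever no $H^k_{\mathcal A}(B)$ has a nonzero subobject supported in $\{p\ge k\}$.*

*Proof.* Let $p$ be a perversity, and let $E\in\mathcal A$ have no nonzero subobject supported in $\{p\ge k\}$. By Lemma 3.3(4), the generic points of $\operatorname{supp}E$ have $p<k$. So do its isolated closed points, since they carry direct summands. Hence
$$\operatorname{supp}E\subset\{p\le k\}. \tag{4.2}$$

Let $B$ be as in the statement and let $F\in\mathcal A$ be supported in $\{p\ge l\}$. Then $\operatorname{Hom}(F[-l],H^k_{\mathcal A}(B)[-k])=0$ for all $k$. For $k>l$ this holds for degree reasons, for $k=l$ by hypothesis, and for $k<l$ because the supports are disjoint by (4.2). So $B\in\mathcal U^\perp$.

Given $M\in\mathcal D$, take the least $k$ for which $H^k_{\mathcal A}(M)$ has a nonzero subobject supported in $\{p\ge k\}$. Let $F$ be the largest such subobject; it exists by Lemma 3.3(5).

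By (4.2), $F$ and $\tau_{<k}M$ have disjoint supports. So the inclusion of $F$ lifts to a morphism $F[-k]\to M$. Passing to its cone replaces $H^k_{\mathcal A}(M)$ by $H^k_{\mathcal A}(M)/F$ and leaves the other cohomology unchanged. Finitely many such steps give $M\in\mathcal U*\mathcal U^\perp$.

Conversely, suppose that $\mathcal U$ is an aisle and that $p(y)\ge k+2$, where $k=p(\eta_j)$ and $y\in\overline{\{\eta_j\}}$. Take a triangle $A\to\mathcal O_{C_j}[-k-1]\to B$ with $A\in\mathcal U$ and $B\in\mathcal U^\perp$.

The least degree $l$ in which $B$ has cohomology at $\eta_j$ satisfies $l\le k+1$. Choose $x\in C_j$ over $y$. The local Ext module $\operatorname{Ext}^l(\mathcal O_{C_j},B)_x$ is nonzero, as one sees by localizing at $\eta_j$. By Nakayama's lemma, a parameter of $C_j$ does not act surjectively on it.

Hence $\operatorname{Hom}(\mathcal O_x,B[l+1])\ne0$. But $\mathcal O_x[-l-1]\in\mathcal U$, a contradiction. ∎

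### 4.2. Proof of Theorem 1.2

Fix a bounded pre-aisle $\mathcal U\subset\mathcal D^{\le N}$. Call $(\mathcal A,p)$ an *approximation* if $\mathcal A$ is standard, $p$ is monotone and bounded, and $\mathcal U(\mathcal A,p)\subset\mathcal U$.

The next lemma detects the failure of equality on a single block or a single curve.

**Lemma 4.2.** *Let $(\mathcal A,p)$ be an approximation with $\mathcal U_0=\mathcal U(\mathcal A,p)\ne\mathcal U$. Then one of the following holds:*

- (a) *$Q[-p(y)-1]\in\mathcal U$ for some closed point $y$ and some nonzero $Q\in\mathcal A_y$;*
- (b) *for some $j\notin T$ and $k=p(\eta_j)+1$, every closed point of $\overline{\{\eta_j\}}$ has $p\ge k$, and $\mathcal O_{C_j}(a)[-k]\in\mathcal U$ for some $a$.*

*Proof.* Shifting an object of $\mathcal U\setminus\mathcal U_0$, we find $M\in\mathcal U$ with $M\notin\mathcal U_0$ and $M[1]\in\mathcal U_0$. Thus $\operatorname{supp}H^l_{\mathcal A}(M)\subset\{p\ge l-1\}$ for all $l$.

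Let $k$ be the largest integer such that $H=H^k_{\mathcal A}(M)$ is not supported in $\{p\ge k\}$. Then $\tau_{>k}M$ is supported in $\{p\ge k+1\}$.

Suppose that $Q\in\mathcal A$ and that $\varphi:M\to Q[-k]$ induces a map $H\to Q$ whose cokernel is supported in $\{p\ge k\}$. The long exact sequence shows that the cone of $\varphi$ lies in $\mathcal U_0$. Hence $Q[-k]\in\mathcal U$. We now construct such a $\varphi$.

Suppose first that $\operatorname{supp}H$ contains a closed point $y$ with $p(y)=k-1$. By Lemma 3.3(2), $H$ has a nonzero quotient $Q\in\mathcal A_y$. Since $y\notin\operatorname{supp}\tau_{>k}M$, the map $\tau_{\le k}M\to Q[-k]$ extends to $M$. This gives (a).

Otherwise $\operatorname{supp}H$ contains some $\eta_j$ with $p(\eta_j)=k-1$, and all closed points of $\overline{\{\eta_j\}}$ have $p\ge k$. Choose a nonzero map $H\to\mathcal O_{C_j}(a)$.

The obstruction to extending it to $M$ is a morphism $(\tau_{>k}M)[k-1]\to\mathcal O_{C_j}(a)$. By Lemma 2.3 it vanishes once $a$ is increased. The cokernel of $H\to\mathcal O_{C_j}(a)$ is supported on closed points of $\overline{\{\eta_j\}}$. This gives (b). ∎

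Define the *weight* of an approximation by
$$w(\mathcal A,p)=\sum_{j\notin T}\bigl(2p(\eta_j)+1\bigr)+\sum_{y\text{ closed}}2n_y\,p(y).$$
Each of the $|I|$ curves contributes one term. The contribution is odd if the curve is uncontracted and even if it is contracted.

Approximations exist: take $\operatorname{Per}$ and a very negative constant $p$.

Every block $\mathcal A_y$ contains an object $\Phi(\mathcal O_x)$. So Lemma 2.2 gives $p(y)\le N$, and hence $p\le N$ everywhere. This bound is independent of $\Phi$, so there is an approximation of maximal weight.

**Lemma 4.3.** *Some approximation of maximal weight does not satisfy (a).*

*Proof.* Start with any approximation of maximal weight. Let $n_y>0$, put $k=p(y)$, and consider
$$\mathcal T=\{Q\in\mathcal A_y\mid Q[-k-1]\in\mathcal U\}.$$
This class is closed under extensions. It is closed under quotients because $\mathcal A_y[-k]\subset\mathcal U$. So it is a torsion class.

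Apply Proposition 3.4, and let $p'$ be the pullback of $p$ to $\operatorname{Sp}\mathcal A'$. The generators (4.1) for $(\mathcal A',p')$ that are supported over $y$ lie in $(\mathcal A_y*\mathcal T'[-1])[-k]\subset\mathcal U$. The other generators are unchanged. So $(\mathcal A',p')$ is an approximation, and its weight is $w(\mathcal A,p)+|T\setminus T'|$.

By maximality $T'=T$, and therefore $\mathcal T'=\mathcal T$.

We repeat this step and show that the process stops. Since $\mathcal U$ is bounded, there is $c\ge0$ such that all objects of $\mathcal U\cap\mathcal D_y$ have $\mathcal A$-cohomology in degrees $\le k+c$.

Suppose that $c\geq1$ and let $M$ be such an object. Both $M[c-1]$ and $\tau_{\le k}(M[c-1])$ lie in $\mathcal U$, so $H^{k+c}_{\mathcal A}(M)\in\mathcal T$. Hence $M$ has $\mathcal A'$-cohomology in degrees $\le k+c-1$. After at most $c$ steps, $\mathcal T=0$.

These steps do not affect other blocks, so we can treat in turn the finitely many $y$ with $n_y>0$.

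Finally, if $n_y=0$, the block has a single simple object $\mathcal O_x$. Increase $p(y)$ to the largest $k$ with $\mathcal O_x[-k]\in\mathcal U$. This gives an approximation of the same weight. Since every nonzero object of such a block has $\mathcal O_x$ as a quotient, (a) now fails at every closed point. ∎

**Lemma 4.4.** *An approximation satisfying (b) does not have maximal weight.*

*Proof.* Write $\mathcal A=\mathcal P(T,\theta)$, and let $j,k,a$ be as in (b). We have $\mathcal O_x[-k]\in\mathcal U$ for all $x\in C_j$. So $\mathcal O_{C_j}(a')[-k]\in\mathcal U$ for all $a'\ge a$.

*Case 1: some closed point $y\in\overline{\{\eta_j\}}$ has $p(y)>k$.* Choose $x\in C_j$ over $y$. Then $\mathcal O_x[-k-1]\in\mathcal U$. The triangles
$$\mathcal O_x[-1]\to\mathcal O_{C_j}(a'-1)\to\mathcal O_{C_j}(a')$$
give $\mathcal O_{C_j}(a')[-k]\in\mathcal U$ for all $a'$. By (4.1) we may increase $p(\eta_j)$ to $k$. The weight increases by two.

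*Case 2: $p=k$ at all closed points of $\overline{\{\eta_j\}}$.* We contract $C_j$. Put $T^+=T\cup\{j\}$ and let $y^+$ be the resulting closed point. Let $p^+(y^+)=k$, and let $p^+=p$ elsewhere. The function $p^+$ is monotone.

Let $L$ be a line bundle of degree one on $C_j$ and degree zero on the other curves. After perturbing $\theta$ within its alcove, all the functionals $\theta_m=\theta(-\otimes L^{-m})$ are generic. Then
$$\mathcal A^m:=\mathcal P(T^+,\theta_m)=\mathcal P(T^+,\theta)\otimes L^m$$
is standard. Its blocks other than the one at $y^+$ are blocks of $\mathcal A$. Tensoring with $L$ preserves $\mathcal A$ and its blocks.

The heart $\mathcal A^0$ is a lower tilt of $\mathcal A$. So each of the finitely many simple objects $S$ of its block at $y^+$ lies in $\mathcal A[1]$ or in $\mathcal A$. In $\operatorname{Sp}\mathcal A$, it is supported in $\overline{\{\eta_j\}}\subset\{p\ge k-1\}$.

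If $S\in\mathcal A[1]$, then $(S\otimes L^m)[-k]\in\mathcal U(\mathcal A,p)$ for all $m$.

If $S\in\mathcal A$, filter it as in Lemma 3.3(4). For large $m$, each factor of $S\otimes L^m$ is either some $\mathcal O_{C_j}(a')$ with $a'\ge a$, or a finite length object supported where $p=k$. So again $(S\otimes L^m)[-k]\in\mathcal U$.

By (4.1), $(\mathcal A^m,p^+)$ is an approximation for large $m$. The contribution of $C_j$ to the weight has increased from $2k-1$ to $2k$, and the other contributions are unchanged. ∎

The approximation of Lemma 4.3 satisfies neither (a) nor (b). By Lemma 4.2 it equals $\mathcal U$. This proves Theorem 1.2. ∎

### 4.3. Simple objects and the proof of Theorem 1.1

For a pre-aisle $\mathcal U$, put $\mathcal H=\mathcal U\cap\mathcal U[1]^\perp$. Call a nonzero $G\in\mathcal H$ *simple* if every nonzero morphism from an object of $\mathcal U$ to $G$ has its fibre in $\mathcal U$. When $\mathcal U$ is an aisle, these are the simple objects of its heart.

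**Lemma 4.5.** *For $\mathcal U=\mathcal U(\mathcal A,p)$, the simple objects are exactly the objects $S[-p(y)]$ with $S$ simple in $\mathcal A_y$.*

*Proof.* Let $k=p(y)$. Near $y$, an object $M\in\mathcal U$ has no $\mathcal A$-cohomology in degrees above $k$. So $S[-k]\in\mathcal H$, and a nonzero map $M\to S[-k]$ is surjective on $H^k_{\mathcal A}$. Its fibre therefore lies in $\mathcal U$, and $S[-k]$ is simple.

Next, a nonzero map $G\to G'$ between simple objects is invertible. Let $F\in\mathcal U$ be its fibre. If $F\to G$ were nonzero, its fibre $G'[-1]$ would lie in $\mathcal U$, which is impossible. So $G'\cong G\oplus F[1]$, and $F[1]\in\mathcal U[1]\cap\mathcal U[1]^\perp=0$.

It remains to show that every nonzero $G\in\mathcal H$ has a nonzero map to or from some $S[-p(y)]$. If $G$ is supported on closed points, it lies in $\bigoplus_y\mathcal A_y[-p(y)]$ and this is clear.

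Otherwise let $\eta_j\in\operatorname{supp}G$. Choose $x\in C_j$ that lies on no other curve and is not an associated point of any cohomology sheaf of $G$. Let $l$ be the least degree with $H^l(G)_x\ne0$. Then $l\le p(\eta_j)\le p(x)$.

The sheaf $H^l(G)$ has depth one at $x$, so there is a nonzero map $\mathcal O_x[-l-1]\to G$. Since $G\in\mathcal U[1]^\perp$, this forces $l\ge p(x)-1$. If $l=p(x)-1$, we are done. If $l=p(x)$, then $G$ is a sheaf placed in degree $l$ near $x$, and it maps nontrivially to $\mathcal O_x[-l]$. ∎

*Proof of Theorem 1.1.* A perversity is bounded. So the map is well defined and surjective by Proposition 4.1 and Theorem 1.2.

Suppose that $\mathcal U(\mathcal A,p)=\mathcal U(\mathcal A',p')$, where $\mathcal A=\Phi\mathcal P(T,\theta)$ and $\mathcal A'=\Phi'\mathcal P(T',\theta')$. By Lemma 4.5 the blocks correspond, and $\mathcal A'_y=\mathcal A_y[k_y]$ for some integers $k_y$.

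The block $\mathcal A'_y$ contains some $\Phi'(\mathcal O_x)$. Then $\Phi^{-1}\Phi'(\mathcal O_x)$ has cohomology sheaves only in degrees $-k_y-1$ and $-k_y$. Lemma 2.2 gives $k_y\in\{0,-1\}$, and by symmetry $k_y=0$. Thus $p=p'$ on closed points.

By Lemma 3.3(2), the aisle of $\mathcal A$ is the left orthogonal of the categories $\mathcal A_y[-l]$ with $l>0$. Hence $\mathcal A=\mathcal A'$. Finally, $p(\eta_j)$ is the largest $k$ with $\mathcal O_{C_j}[-k]\in\mathcal U(\mathcal A,p)$, so $p=p'$.

If $T=I$, then $\operatorname{Sp}\mathcal A$ is a point and $\mathcal A\in\mathbb L$ by Proposition 3.2(2). This is case (1).

If $T\ne I$, then $\mathcal H$ has infinitely many simple objects by Lemma 4.5. Since $K$ has finite rank, $\mathcal H$ is not of finite length. By Proposition 4.1,
$$\mathcal O_{C_j}(a)[-p(\eta_j)]\in\mathcal H\qquad(j\notin T,\ a\in\mathbb Z). \tag{4.3}$$

If $p$ is constant, then $\mathcal H$ is a shift of $\mathcal A$ and is noetherian. Otherwise, as $C$ is connected, $p(y)=p(\eta_j)+1$ for some $y\in\overline{\{\eta_j\}}$. Choose $x\in C_j$ over $y$. The maps $\mathcal O_{C_j}(a)\to\mathcal O_{C_j}(a+1)$ vanishing at $x$ then give an infinite chain of proper epimorphisms between the objects (4.3). So $\mathcal H$ is not noetherian. ∎

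**Example 4.6.** Take the $A_n$ surface singularity and $T=\emptyset$. Put $p=j$ on $C_j$, except that $p=j+1$ at the node $C_j\cap C_{j+1}$. This is a perversity.

Its heart contains objects $\mathcal O_x[-1]$ and $\mathcal O_{x'}[-n]$. By Lemma 2.2, its image under any mutation equivalence has cohomology sheaves in degrees $1$ and $n$. So for large $n$ it is not a tilt of any length heart, even up to shift, and does not occur among the intermediate hearts of [Sh].

## 5. Applications

### 5.1. Spherical objects

*Proof of Corollary 1.3.* Let $\mathcal U$ be the pre-aisle generated by $G$ and $\mathcal D^{\le-N}$. For large $N$ it is bounded, and $\operatorname{Hom}(\mathcal U[1],G)=0$.

We claim that $G$ is simple in the sense of §4.3. Consider the objects $M\in\mathcal U$ such that every nonzero map $M\to G$ has its fibre in $\mathcal U$. They include $G$, because $\operatorname{End}G=\mathbb C$. They include its positive shifts and $\mathcal D^{\le-N}$, which have no nonzero maps to $G$.

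They are also closed under extensions. Indeed, let $M_1\to M\to M_2$ be a triangle whose outer terms have the property, and let $\varphi:M\to G$ be nonzero. If $\varphi|_{M_1}\neq0$, the fibre of $\varphi$ is an extension of $M_2$ by the fibre of $\varphi|_{M_1}$. Otherwise $\varphi$ factors through a nonzero map $M_2\to G$, and its fibre is an extension of the fibre of that map by $M_1$. This proves the claim.

By Theorem 1.2 and Lemma 4.5, $G$ is a shift of a simple object $S$ of a block $\mathcal A_y$ of a standard heart $\mathcal A=\mathsf L_\xi$. If $n_y=0$, then $S=\Phi(\mathcal O_x)$.

Let $n_y>0$. Then $S\in\mathsf L$, we have $\xi(S)=0$, and $\xi>0$ on the proper nonzero subobjects of $S$ in $\mathsf L$. By (3.1), some $\zeta\in\mathbb E$ vanishes on $S$. After adding a large multiple of $\xi$, it is also positive on these subobjects. Perturbing $\zeta$ within the hyperplane $\zeta(S)=0$, we may assume that it lies on at most one wall.

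Take a generic $\theta$ close to $\zeta$ with $\theta(S)>0$. Then $S\in\mathsf L_\theta\in\mathbb L$. The functional $\zeta$ is nonnegative on the simple objects of $\mathsf L_\theta$ and vanishes on at most one of them. So $S$ is filtered by that simple object. Since $\operatorname{End}S=\mathbb C$, it equals that simple object. ∎

In case (S), every heart in $\mathbb L$ is the image of $\operatorname{Per}$ under spherical twists [Br]. So every spherical object is obtained from one of the $|I|+1$ simple objects of $\operatorname{Per}$ by twists and a shift.

### 5.2. Stability conditions

*Proof of Corollary 1.4.* Let $\sigma$ be a stability condition with central charge $Z$. By Theorem 1.1, its heart comes from a pair $(\mathcal A,p)$. This heart contains an object of class $\pm\delta$, so $Z(\delta)\ne0$. After rotating $\sigma$, we may assume that $Z(\delta)\notin\mathbb R$.

Suppose that the new heart has $T\neq I$. By (4.3), it contains objects of all classes $\pm([\mathcal O_{C_j}]+a\delta)$, $a\in\mathbb Z$, with a fixed sign. Their central charges cannot all lie in the closed upper half-plane. So $T=I$.

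Thus every orbit of the $\mathbb C$-action contains a stability condition whose heart lies in $\mathbb L$. The stability conditions with a given heart in $\mathbb L$ form a connected set. The sets belonging to hearts related by a simple tilt have intersecting closures [Br, HiW]. Hence $\operatorname{Stab}\mathcal D$ is connected. ∎

The components described in [Br, HiW] are therefore the whole spaces.

### 5.3. Autoequivalences of surfaces of general type

*Proof of Corollary 1.5.* Let $\pi:Y\to Y_{\rm can}$ be the canonical model and let $\Psi\in\operatorname{Aut}D^b(Y)$. The functor $\Psi$ induces an automorphism of the canonical ring, hence of $Y_{\rm can}$, and this lifts to $Y$. After composing with an automorphism of $Y$, we may assume that $\Psi$ preserves the category of complexes supported on each fibre of $\pi$; see [IU, To2].

If a fibre is a point $x$, then $\Psi(\mathcal O_x)$ is a shift of $\mathcal O_x$.

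Over a singular point of $Y_{\rm can}$, the category is $\mathcal D(X)$ for the corresponding Kleinian singularity. The heart $\Psi(\operatorname{coh})$ comes from a pair $(\Phi\mathcal P(T,\theta),p)$. Its distinct simple objects are completely orthogonal, so Lemmas 3.3(3) and 4.5 force $T=\emptyset$. By Lemma 4.5, $\Phi^{-1}\Psi$ takes each skyscraper sheaf on this fibre to a shifted skyscraper sheaf.

The twists composing $\Phi$ are defined on all of $D^b(Y)$, and they fix the objects supported on other fibres. Treating the singular points in turn, we obtain an autoequivalence that takes every skyscraper sheaf to a shifted skyscraper sheaf. The shift is constant because $Y$ is connected. Such an autoequivalence is a composite of a shift, an automorphism and tensoring with a line bundle [Hu, Corollaries 5.23 and 6.14]. ∎
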